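\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\voct}{v_{\mathrm{oct}}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title{Spanning Trees, Hyperbolic Volume and the Growth of the Colored Jones Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $N$-th Kashaev invariant of an alternating link $L$ is a sum of $\det(L)^{N-1}$ roots of unity, and deduce that the volume conjecture implies the Vol-Det conjecture. We prove the Vol-Det inequality unconditionally for the right-angled volume of every prime alternating link, and we prove its analogue for every hyperbolic polyhedron. The same method gives a sharp lower bound, in terms of the Lobachevsky function, for the number of perfect matchings of a planar bipartite graph.
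\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $J_{N,L}(q)$ be the colored Jones polynomial of a link $L$, normalized to be $1$ on the unknot, so that $J_{2,L}$ is the Jones polynomial. The coefficients of these polynomials are studied largely because they see hyperbolic volume. Dasbach and Lin bounded the volume of an alternating knot on both sides by two coefficients of $J_{2,L}$ \cite{DL}, and Futer, Kalfagianni and Purcell extended such bounds to wider classes of links \cite{FKP}. Champanerkar and Kofman showed that the Mahler measure converges under twisting, as the volume does \cite{CK}. Elhamdadi, Hajij and Saito showed that the lowest coefficients stabilize when crossings are added to the twist regions of an alternating diagram \cite{EHS}.

Two conjectures predict sharp forms of this relation. The first uses all the colors. The \emph{Kashaev invariant} is $K_N(L)=J_{N,L}(e^{2\pi i/N})$, and the volume conjecture \cite{Ka2,MM} asserts that for a hyperbolic link
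\[
\lim_{N\to\infty}\frac{2\pi}{N}\log|K_N(L)|=\vol(S^3\setminus L).
\]
See \cite{Oh,JM} for some proved cases. The second uses only $N=2$. For an alternating link, the sum of the absolute values of the coefficients of $J_{2,L}$ is the determinant $\det(L)$, which counts the spanning trees of the Tait graph \cite{Th}. The Vol-Det conjecture of Champanerkar, Kofman and Purcell \cite{CKP1} asserts that
\begin{equation}\label{voldet}
\vol(S^3\setminus L)<2\pi\log\det(L)
\end{equation}
for every hyperbolic alternating link. They showed that $2\pi$ cannot be lowered. The inequality is known for knots with at most $16$ crossings \cite{CKP1}, for two-bridge links and alternating $3$-braids \cite{Bu}, and when the crossing number is very large compared to the twist number \cite{Bu,EV}. It holds in general with a larger constant \cite{St}. Biperiodic versions are studied in \cite{CKL}.

In this paper we connect the two conjectures. We show that the determinant bounds the Kashaev invariants of all colors, with exactly the constant in (\ref{voldet}), and that it bounds volumes of polyhedra with the same constant. We do not prove (\ref{voldet}) itself. The following example illustrates what we do prove. Throughout, $\voct=3.6638\ldots$ is the volume of the regular ideal octahedron.

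\begin{example}
The figure-eight knot has determinant $5$. Its Kashaev invariants stay below $5^{N-1}$:
\begin{center}
\begin{tabular}{c|ccccc}
\hline
$N$&2&3&4&5&6\\
\hline
$K_N(4_1)$&5&13&27&$46+2\sqrt5$&89\\
$5^{N-1}$&5&25&125&625&3125\\
\hline
\end{tabular}
\end{center}
Next, let $G$ be the graph of a convex polyhedron, let $\tau(G)$ be its number of spanning trees, and let $P(G)$ be the right-angled ideal polyhedron with one vertex for each edge of $G$. In the following table the fourth column stays below the fifth.
\begin{center}
\begin{tabular}{c|cccc}
\hline
$G$&$\tau(G)$&$\vol P(G)$&$\vol P(G)+\voct/2$&$\pi\log(\tau(G)/2)$\\
\hline
tetrahedron&16&3.66&5.50&6.53\\
square pyramid&45&6.02&7.85&9.78\\
triangular prism&75&7.33&9.16&11.39\\
cube&384&12.05&13.88&16.52\\
\hline
\end{tabular}
\end{center}
\end{example}

\subsection{Main Results}
Let $\Lambda$ be the Lobachevsky function. Our first result concerns planar graphs. The other results rest on it and on its proof.\\

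{\bf Theorem \ref{entropy}} {\em Let $B$ be a finite planar bipartite graph with positive edge weights $w_e$, and let $Z(B,w)$ be the weighted count of its perfect matchings. If the numbers $p_e\ge0$ add up to $1$ at every vertex, then
\[
\log Z(B,w)\ \ge\ \sum_e\Big(\frac{\Lambda(\pi p_e)}{\pi}+p_e\log w_e\Big).
\]}

For arbitrary bipartite graphs, the known inequality of this form has the Bethe entropy in place of $\Lambda$. It is due to Gurvits \cite{Gu}, building on Schrijver \cite{Sch}. The right-hand side above has the form of Kenyon's exact formula for the free energy of an isoradial lattice \cite{Ke}, so the theorem turns that formula into a lower bound for all planar bipartite graphs. For example, a $3$-regular bipartite graph on $2m$ vertices has at least $(4/3)^m$ perfect matchings \cite{Vo}, and a $4$-regular one has at least $(27/16)^m$ \cite{Sch}. These constants are optimal. For planar graphs we raise them to $1.3813\ldots$ and $1.7916\ldots$, which are again optimal (Corollary \ref{regular}).

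For the colored Jones polynomial we obtain:\\

{\bf Theorem \ref{kashaev}} {\em Let $L$ have a connected diagram whose Tait graph has $\tau$ spanning trees. Then $K_N(L)$ is a sum of $\tau^{N-1}$ roots of unity. In particular, if the diagram is alternating, then
\[
|K_N(L)|\le\det(L)^{N-1}\qquad\text{for all }N\ge2.
\]
If $\tau\ge2$, then $\limsup_N|K_N(L)|^{1/N}\le\tau-1$.}\\

The standard exponential bound, due to Garoufalidis and L\^e \cite{GL}, is in terms of the crossing number. Huynh and L\^e expressed $K_N$ through a quantum determinant attached to a braid \cite{HL}. Theorem \ref{kashaev} shows that the volume conjecture implies the Vol-Det conjecture (Corollary \ref{implies}).

For polyhedra the inequality is unconditional:\\

{\bf Theorem \ref{polyhedra}} {\em Let $G$ be a $2$-connected planar graph with $3$-connected components $G_1,\dots,G_s$. Then
\[
\sum_{i=1}^s\Big(\vol P(G_i)+\frac{\voct}{2}\Big)\le\pi\log\frac{\tau(G)}{2},
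\]
and $\pi$ cannot be replaced by a smaller constant.}\\

This proves (\ref{voldet}) for the right-angled volume of every prime alternating link (Corollary \ref{rightangled}). It also shows that a convex hyperbolic polyhedron with graph $G$ has volume less than $\pi\log\tau(G)$ (Corollary \ref{convex}), and it bounds the volume of a link uniformly under twisting (Corollary \ref{twist}).

The idea is to count $n$-tuples of perfect matchings with weights that are powers of $q=e^{\pi i/(n+1)}$. Such $q$-counts are the $\mathfrak{sl}_n$ web evaluations of Murakami, Ohtsuki and Yamada \cite{MOY}. They are related to dimers in \cite{DKS,DKOPT}. Our value of $q$ corresponds to level one, where it is well known that all simple objects are invertible, and so the count collapses to a product. We use that this product is both a lower bound for the ordinary count and the summand in Kashaev's state sum. We prove the product formula directly, using the ladders and the skew Howe action of Cautis, Kamnitzer and Morrison \cite{CKM}.

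\subsection{Organization of the Paper}
Section \ref{review} fixes notation and states the results that we quote. Section \ref{colorings} proves the product formula. Section \ref{main} contains the proofs of the three theorems above. Section \ref{connection} applies them to the Vol-Det conjecture and to twist regions. Section \ref{open} lists some questions that remain.

\section{Preparing the Ground}\label{review}
The Lobachevsky function is $\Lambda(\theta)=-\int_0^\theta\log|2\sin t|\,dt$. It is continuous, it is concave on $[0,\pi/2]$, and $\voct=8\Lambda(\pi/4)$. For an integer $N\ge2$ we put
\[
n=N-1,\qquad q=e^{\pi i/N},\qquad \{j\}=2\sin\frac{\pi j}{N},\qquad [j]=\frac{q^j-q^{-j}}{q-q^{-1}}=\frac{\{j\}}{\{1\}}.
\]
The factorials $\{a\}!$, $[a]!$ and the binomials $\qb{x}{a}$ are formed as usual. Since $\{N-j\}=\{j\}$ and $\{n\}!=N$, we have
\begin{equation}\label{root}
[N]=0,\qquad \qb{n}{a}=1,\qquad \{a\}!\,\{n-a\}!=N\qquad(0\le a\le n).
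\end{equation}
Comparing a Riemann sum with its integral gives, uniformly in $0\le a\le n$,
\begin{equation}\label{stirling}
\log\{a\}!=-\frac{N}{\pi}\Lambda\Big(\frac{\pi a}{n}\Big)+O(\log N).
\end{equation}

Graphs are finite and may have multiple edges. The two vertex classes of a bipartite graph $B$ are called white and black. We write $Z(B,w)=\sum_M\prod_{e\in M}w_e$, where $M$ runs over the perfect matchings, and $Z(B)$ when all the weights are $1$.

\begin{definition}
A \emph{fractional matching} of $B$ is a function $p\ge0$ on the edges with sum $1$ at every vertex. We put
\[
h(p)=\frac1\pi\sum_e\Lambda(\pi p_e).
\]
An \emph{$n$-matching} is a function $a\ge0$ on the edges, with integer values and with sum $n$ at every vertex. A \emph{coloring} of $a$ is a choice of sets $S_e\subset\{1,\dots,n\}$ with $|S_e|=a_e$, such that the sets at each vertex partition $\{1,\dots,n\}$. We write $C(a)$ for the number of colorings.
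\end{definition}
In a coloring, the edges that carry a given color form a perfect matching. Hence
\begin{equation}\label{power}
Z(B,w)^n=\sum_aC(a)\prod_ew_e^{a_e},
\end{equation}
where $a$ runs over the $n$-matchings.

Let $D$ be a connected link diagram with $c\ge1$ crossings. Shade its regions in checkerboard fashion. The \emph{Tait graph} $G$ has a vertex for each shaded region and an edge for each crossing. Choose an edge of $D$ and \emph{star} the two regions next to it. The \emph{state graph} $B_D$ is the planar bipartite graph whose white vertices are the $c$ crossings, whose black vertices are the $c$ unstarred regions, and whose edges are the corners of the unstarred regions.

\begin{proposition}\cite{Kau}\label{states}
Send a perfect matching of $B_D$ to the set of crossings that are matched with shaded regions. This is a bijection onto the spanning trees of $G$.
\end{proposition}

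We use Kashaev's state sum \cite{Ka1}. It computes $K_N$ by \cite{MM}, and the form below is due to Yokota \cite{Yo}. See also \cite{Oh}.

\begin{proposition}\label{statesum}
There are roots of unity $u(a)$ such that
\[
K_N(L)=\sum_au(a)\,\frac{N^c}{\prod_e\{a_e\}!},
\]
where $a$ runs over the $n$-matchings of $B_D$.
\end{proposition}
We recall how this form arises when $D$ is cut open at the chosen edge. A labeling of the edges of $D$ by residues modulo $N$ gives each corner a number in $\{0,\dots,n\}$. Kashaev's $R$-matrix vanishes unless the four numbers $a_1,\dots,a_4$ at a crossing add up to $n$. In that case it is a root of unity times $N/\prod_j\{a_j\}!$. The numbers in an unstarred region add up to $-1$ modulo $N$, and so to at least $n$. Their total over all regions is $cn$. Therefore each unstarred region has sum exactly $n$, and the starred regions contain only zeros.

Finally, let $G$ be a simple $3$-connected planar graph. By Andreev's theorem there is a right-angled ideal polyhedron $P(G)$ in $\mathbb H^3$ whose graph is the medial graph of $G$. It is called the \emph{rectification} of $G$; see \cite{Be}. Its graph is a link projection with Tait graph $G$. We compute its volume with the following formula.

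\begin{lemma}\cite{Mi}\label{milnor}
In the upper half-space model, let $T$ be the Euclidean triangle spanned by the center of a circle and by a chord that subtends the angle $2\alpha\le\pi$. The region that lies over $T$, and above the hemisphere on that circle, has volume $\Lambda(\alpha)$.
\end{lemma}

\section{Counting Colorings of Planar Graphs at a Root of Unity}\label{colorings}
We first prove the product formula for certain sequences of moves on a row of integers. Then we show that sweeping a line across a planar graph produces such a sequence.

\subsection{Rows and Transfers}
A \emph{row} is a finite sequence of \emph{columns}, each with an entry in $\{0,\dots,n\}$. A column is \emph{empty} if its entry is $0$, and \emph{full} if its entry is $n$. We allow two kinds of moves.
\begin{enumerate}
\item A \emph{transfer} of $a\ge0$ units from a column with entry $x$ to an adjacent column with entry $y$, where $a\le x$ and $y+a\le n$. The entries become $x-a$ and $y+a$. The weight of this move is
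\[
\sqrt{\qb{x}{a}\qb{y+a}{a}}\ >0.
\]
\item The insertion or deletion, at any position, of an empty or a full column. The weight of this move is $1$.
\end{enumerate}
A \emph{history} is a sequence of moves that begins and ends with the row without columns. A \emph{coloring} of a history assigns to each column, at each stage, a subset of $\{1,\dots,n\}$ whose size is the entry of the column. A transfer must remove $a$ elements from the first set and add the same $a$ elements to the second set. No other changes of the sets are allowed.

\begin{lemma}\label{history}
For every history there are integers $d(\sigma)$, one for each coloring $\sigma$, such that $\sum_\sigma q^{d(\sigma)}$ is the product of the weights of the moves.
\end{lemma}
\begin{proof}
We first get rid of insertions and deletions. A full column can be exchanged with a neighbor of entry $y$, by transferring $n-y$ units to the neighbor. An empty column can be exchanged with a neighbor of entry $x$, by transferring $x$ units from the neighbor. Both moves have weight $1$, by (\ref{root}). In a coloring, both are forced to exchange the two sets.

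Suppose that the history inserts $k$ full columns and $l$ empty columns in all. Start instead with a store of $k$ full columns on the left and a store of $l$ empty columns on the right. Replace each insertion by exchanges that bring a column from its store, and each deletion by exchanges that take a column to its store. This changes neither the colorings nor the product of the weights. We obtain a sequence of transfers on $m=k+l$ columns, which begins and ends with the row
\[
\lambda=(n,\dots,n,0,\dots,0).
\]

Consider a complex vector space graded by the rows $x=(x_1,\dots,x_m)$. Suppose that it has operators $E_i$ and $F_i$, for $1\le i<m$, such that $E_i$ changes the degree by moving one unit from column $i+1$ to column $i$, and $F_i$ does the opposite. Suppose also that
\begin{equation}\label{commute}
E_iF_j-F_jE_i=\delta_{ij}\,[x_i-x_{i+1}]\qquad\text{on vectors of degree }x.
\end{equation}
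Let $v\neq0$ be a vector of degree $\lambda$ that is killed by every $E_i$.

To a transfer of $a$ units we associate $E_i^a/[a]!$ or $F_i^a/[a]!$, according to its position and direction. This makes sense because $[a]!\ne0$ for $a\le n$. Let $U$ be the product of these operators over our sequence. Using (\ref{commute}) to move each $E_i$ to the right, we can write $Uv$ as a combination of words in the $F_i$ applied to $v$. Since $U$ preserves the degree, only the empty word occurs. Thus $Uv=\kappa v$, where the number $\kappa$ is determined by (\ref{commute}), $U$ and $\lambda$. We compute $\kappa$ in two different spaces.

\emph{The first space} is $W^{\otimes n}$, where $W$ has a basis indexed by the sequences $s\in\{0,1\}^m$. A basis vector of $W^{\otimes n}$ records which colors lie in which columns, and its degree is the row of the sizes of these sets. On $W$, let $e_i$ change $(s_i,s_{i+1})=(0,1)$ to $(1,0)$ and kill all other basis vectors. Let $f_i$ be its transpose, and let $k_i$ multiply a basis vector by $q^{s_i-s_{i+1}}$. Then $e_if_j-f_je_i=\delta_{ij}[s_i-s_{i+1}]$, and $W$ is the usual exterior algebra module of $U_q(\mathfrak{gl}_m)$. Its tensor power satisfies (\ref{commute}), with
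\[
E_i=\sum_{r=1}^nk_i^{\otimes(r-1)}\otimes e_i\otimes1^{\otimes(n-r)},\qquad
F_i=\sum_{r=1}^n1^{\otimes(r-1)}\otimes f_i\otimes(k_i^{-1})^{\otimes(n-r)}.
\]
Let $X_r$ be the $r$-th summand of $E_i$. We have $X_r^2=0$, and $X_{r'}X_r=q^2X_rX_{r'}$ for $r<r'$. Therefore
\[
\frac{E_i^a}{[a]!}=q^{a(a-1)/2}\sum_{r_1<\dots<r_a}X_{r_1}\cdots X_{r_a}.
\]
So $E_i^a/[a]!$ sends a basis vector to a sum over all the ways of moving $a$ colors from column $i+1$ to column $i$, and each coefficient is a power of $q$. The same holds for $F_i^a/[a]!$. The unique basis vector of degree $\lambda$ is killed by every $E_i$. Hence $\kappa=\sum_\sigma q^{d(\sigma)}$ for some integers $d(\sigma)$.

\emph{The second space} has one basis vector $|x\rangle$ for each row $x$. Define operators that change only the $i$-th entry by
\[
b_i\,|\dots,x_i,\dots\rangle=\sqrt{[x_i]}\;|\dots,x_i-1,\dots\rangle,\qquad
b_i^*\,|\dots,x_i,\dots\rangle=\sqrt{[x_i+1]}\;|\dots,x_i+1,\dots\rangle.
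\]
They are well defined because $[0]=[N]=0$. Put $E_i=b_i^*b_{i+1}$ and $F_i=b_{i+1}^*b_i$. For $i\ne j$, every factor of $E_i$ commutes with every factor of $F_j$. For $i=j$, the commutator acts by
\[
[x_i][x_{i+1}+1]-[x_i+1][x_{i+1}]=[x_i-x_{i+1}].
\]
So (\ref{commute}) holds. The vector $|\lambda\rangle$ is killed by every $E_i$, again because $[0]=[N]=0$. In this space the operator of a transfer carries the old row to the new row, multiplied by the weight of the transfer. Hence $\kappa$ is the product of the weights.
\end{proof}

\subsection{Sweeping a Planar Graph}
\begin{proposition}\label{product}
Let $a$ be an $n$-matching of a planar bipartite graph $B$ with vertex set $V$. There are integers $d(\sigma)$, one for each coloring $\sigma$ of $a$, such that
\[
\sum_\sigma q^{d(\sigma)}=\frac{N^{|V|/2}}{\prod_e\{a_e\}!}.
\]
In particular, $C(a)\ge N^{|V|/2}/\prod_e\{a_e\}!$.
\end{proposition}
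\begin{proof}
Replacing an edge $e$ by a path of three edges, with values $a_e$, $n-a_e$, $a_e$, does not change the colorings. By (\ref{root}) it does not change the right-hand side either. So we may assume that $B$ is simple. Draw it with straight edges and with its vertices at distinct heights.

A horizontal line that misses the vertices determines a row, with one column for each edge that it crosses. If the lower end of $e$ is white, its column has entry $a_e$ and represents the set $S_e$. If the lower end is black, its column has entry $n-a_e$ and represents the complement of $S_e$. We describe the moves that take the line upward past a vertex $v$. The edges that reach $v$ from below occupy consecutive columns.

If $v$ is white, insert a full \emph{working column} just to the left of these columns, or at the position of $v$ if there are none. Then do the following.
\begin{itemize}
\item For each lower edge $e$, from left to right, transfer $a_e$ units from the working column to the column of $e$. That column becomes full, and we delete it.
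\item For each upper edge $e$, from right to left, insert an empty column just to the right of the working column, and transfer $a_e$ units into it.
\end{itemize}
The working column is now empty, and we delete it.

If $v$ is black, insert an empty working column in the same place. For each lower edge $e$, transfer its $a_e$ units to the working column and delete its column. For each upper edge $e$, insert a full column and transfer $a_e$ units from it to the working column. Take the edges in the same order as before. The working column is now full, and we delete it.

This defines a history. In a coloring of the history, the same set $S_e$ is transferred at the two ends of $e$. The sets that leave or enter the working column of $v$ partition $\{1,\dots,n\}$. Conversely, every coloring of $a$ prescribes these transfers. So the colorings of the history are the colorings of $a$.

In the weight of each transfer, the binomial that belongs to the column of $e$ is $\qb{a_e}{a_e}$ or $\qb{n}{a_e}$, and both equal $1$. The binomials that belong to the working column of $v$ multiply to $[n]!/\prod_{e\ni v}[a_e]!$. Every edge has two ends, so Lemma \ref{history} gives
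\[
\sum_\sigma q^{d(\sigma)}=\frac{([n]!)^{|V|/2}}{\prod_e[a_e]!}.
\]
Since $\sum_ea_e=n|V|/2$, the numerator and the denominator have the same number of factors. We may therefore replace each $[j]$ by $\{j\}$ and use $\{n\}!=N$. The last assertion follows because $|q|=1$.
\end{proof}

\section{The Main Theorems}\label{main}
\subsection{Perfect Matchings and the Lobachevsky Function}
\begin{theorem}\label{entropy}
Let $B$ be a planar bipartite graph with positive edge weights $w_e$, and let $p$ be a fractional matching. Then
\[
\log Z(B,w)\ge h(p)+\sum_ep_e\log w_e.
\]
\end{theorem}
\begin{proof}
Since $B$ is bipartite, $p$ is a convex combination of perfect matchings, by Birkhoff's theorem. Rounding the coefficients gives $n$-matchings $a^{(n)}$ with $a^{(n)}/n\to p$. By (\ref{power}) and Proposition \ref{product},
\[
Z(B,w)^n\ \ge\ C(a^{(n)})\prod_ew_e^{a_e^{(n)}}\ \ge\ \prod_e\frac{w_e^{a_e^{(n)}}}{\{a_e^{(n)}\}!}.
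\]
Take logarithms, divide by $n$, and let $n\to\infty$ using (\ref{stirling}).
\end{proof}

\begin{corollary}\label{regular}
A $d$-regular planar bipartite graph with $2m$ vertices has at least $\gamma_d^{\,m}$ perfect matchings, where $\gamma_d=\exp(d\Lambda(\pi/d)/\pi)$. The constants $\gamma_3=1.3813\ldots$ and $\gamma_4=1.7916\ldots$ are optimal.
\end{corollary}
\begin{proof}
For the bound, take $p_e=1/d$.

For optimality, consider the honeycomb lattice if $d=3$ and the square lattice if $d=4$. Let $\Delta$ be an equilateral triangle, respectively a square, of side $t$ in the dual lattice. Its sides lie on mirror lines, which bisect edges and miss the vertices. Gluing $\Delta$ to its mirror image along the boundary gives a $d$-regular bipartite graph $B_t$ on the sphere.

For a set $S$ of edges that cross $\partial\Delta$, let $X_S$ be the number of ways to match all the vertices in $\Delta$ using exactly these crossing edges. Then
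\[
Z(B_t)=\sum_SX_S^2\le2^{4t}\max_SX_S^2.
\]
The reflections in the sides of $\Delta$ tile the plane. The quotient by the translations of this reflection group is a graph $T_t$ on a torus, made of $r$ copies of $\Delta$, where $r=6$ or $4$. Using the reflected copies of one set $S$ gives $X_S^r\le Z(T_t)$. Thus
\[
\log Z(B_t)\le\frac2r\log Z(T_t)+O(t),\qquad |V(B_t)|=\frac2r|V(T_t)|.
\]
The free energy per pair of vertices on these tori is known: $2\log Z(T_t)/|V(T_t)|$ tends to $d\Lambda(\pi/d)/\pi$ \cite{Ke,KOS}. So no larger constant works for all the graphs $B_t$.
\end{proof}

Theorem \ref{entropy} improves itself when it is applied to covers.

\begin{lemma}\label{cover}
Let $B$ be a bipartite graph drawn in the sphere, and let $v$ be a vertex. Divide the edges at $v$ into two groups, each consecutive in the cyclic order. Let $Z'$ and $Z''$ be the numbers of perfect matchings that use an edge of the first and of the second group. Then every fractional matching $p$ satisfies
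\[
h(p)\le\log\max(Z',Z'').
\]
\end{lemma}
\begin{proof}
Draw a short arc near $v$ that crosses exactly the edges of the first group. For $m\ge2$, take the $m$-fold cyclic cover of the sphere branched at the ends of the arc. It is again a sphere, so the preimage $\widetilde B$ of $B$ is planar. It consists of lifts $v_1,\dots,v_m$ of $v$ and of $m$ copies of $B-v$. The $i$-th copy is joined to $v_{i+1}$ by the first group and to $v_i$ by the second group, with indices modulo $m$.

Each copy of $B-v$ has a surplus of one vertex in the class opposite to $v$. So a perfect matching of $\widetilde B$ joins each copy to exactly one lift of $v$. Every lift is used once, and therefore all the copies use the same group. Hence $Z(\widetilde B)=Z'^{\,m}+Z''^{\,m}$. Theorem \ref{entropy}, applied to the lift of $p$, gives $m\,h(p)\le\log(Z'^{\,m}+Z''^{\,m})$. Now let $m\to\infty$.
\end{proof}

\subsection{Spanning Trees and the Kashaev Invariant}
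\begin{theorem}\label{kashaev}
Let $L$ have a connected diagram $D$ whose Tait graph has $\tau$ spanning trees. Then $K_N(L)$ is a sum of $\tau^{N-1}$ roots of unity. In particular, if $D$ is alternating, then $|K_N(L)|\le\det(L)^{N-1}$ for all $N\ge2$. If $\tau\ge2$, then
\begin{equation}\label{growth}
\limsup_{N\to\infty}\frac1N\log|K_N(L)|\ \le\ \max_ph(p)\ \le\ \log(\tau-1),
\end{equation}
where $p$ runs over the fractional matchings of $B_D$.
\end{theorem}
\begin{proof}
We may assume that $D$ has $c\ge1$ crossings. The graph $B_D$ is planar and has $2c$ vertices. Substituting Proposition \ref{product} into Proposition \ref{statesum} gives
\[
K_N(L)=\sum_a\ \sum_{\sigma}u(a)\,q^{d(\sigma)},
\]
where $\sigma$ runs over the colorings of $a$. By (\ref{power}) and Proposition \ref{states}, the number of terms is $Z(B_D)^n=\tau^{N-1}$. If $D$ is alternating, then $\tau=\det(L)$.

The sum in Proposition \ref{statesum} has at most $N^{4c}$ terms. By (\ref{stirling}), the term of $a$ has absolute value $\exp(Nh(a/n)+O(\log N))$. This proves the first inequality in (\ref{growth}). If $\tau\ge2$, some edge of $B_D$ lies in at least one perfect matching but not in all of them. Apply Lemma \ref{cover} with this edge alone as the first group. Then $Z',Z''\le\tau-1$, which proves the second inequality.
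\end{proof}
For $N=2$ and an alternating diagram the bound is an equality. For every $N$, it also holds for all Galois conjugates of $K_N(L)$.

\subsection{Spanning Trees and Right-Angled Polyhedra}
For an edge $e$ of a graph $G$, let $\tau^+(G,e)$ and $\tau^-(G,e)$ be the numbers of spanning trees that contain $e$ and that avoid $e$. Let $\mu(G,e)$ be the smaller of the two. Then $2\mu(G,e)\le\tau(G)$.

\begin{lemma}\label{onepiece}
If $G$ is a simple $3$-connected planar graph, then for every edge $e$
\[
\vol P(G)+\frac{\voct}{2}\le\pi\log\mu(G,e).
\]
\end{lemma}
\begin{proof}
Write $P=P(G)$, and let $v_0$ be the vertex of $P$ that corresponds to $e$. Place $v_0$ at $\infty$ in the upper half-space. The four faces $F_1,\dots,F_4$ around $v_0$ become vertical and bound a rectangle. We number them cyclically, so that $F_1$ and $F_3$ correspond to the ends of $e$. Let $v_i$ be the finite end of the edge $F_i\cap F_{i+1}$, with indices modulo $4$. Every other face $f$ lies on a hemisphere and projects to a polygon inscribed in a circle. These polygons tile the rectangle.

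For an edge $\varepsilon$ of a nonvertical face $f$, let $2\alpha(f,\varepsilon)$ be the angle that its projection subtends at the center of the circle of $f$. For a vertical face $f$ put $\alpha(f,\varepsilon)=0$. Let $f'$ be the other face along an edge $\varepsilon$ of a nonvertical face $f$. If $f'$ is not vertical, then the two circles are orthogonal, and each center lies on the same side of the common chord as its own polygon. If $f'$ is vertical, then the chord is a diameter. In both cases
\begin{equation}\label{kite}
\alpha(f,\varepsilon)+\alpha(f',\varepsilon)=\frac\pi2.
\end{equation}
So (\ref{kite}) holds for every edge of $P$ except the four edges at $v_0$, where both terms vanish. Each closed polygon contains the center of its circle. Hence, with Lemma \ref{milnor},
\begin{equation}\label{volume}
\sum_\varepsilon\alpha(f,\varepsilon)=\pi\quad\text{for each nonvertical }f,\qquad
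\vol P=\sum_{f,\varepsilon}\Lambda(\alpha(f,\varepsilon)).
\end{equation}

We now build a planar bipartite graph $B$. Its white vertices are the vertices of $P$ other than $v_0$. Its black vertices are the nonvertical faces and one more vertex $o$, drawn at the position of $v_0$. Join each nonvertical face to its vertices, and join $o$ to $v_1,\dots,v_4$. Define
\[
p(o,v_i)=\frac14,\qquad p(f,v)=\frac{\alpha(f,\varepsilon)+\alpha(f,\varepsilon')}{2\pi},
\]
where $\varepsilon$ and $\varepsilon'$ are the two edges of $f$ at $v$.

The sum of $p$ at $o$ is $1$, and the sum at each $f$ is $1$ by (\ref{volume}). At a white vertex $v$, each edge of $P$ that does not lead to $v_0$ contributes $1/4$, by (\ref{kite}). If $v=v_i$, the missing $1/4$ comes from $o$. Thus $p$ is a fractional matching. All the angles $\alpha$ lie in $[0,\pi/2]$, where $\Lambda$ is concave, and each pair $(f,\varepsilon)$ occurs at two corners of $f$. Therefore
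\begin{equation}\label{concave}
\pi h(p)\ge\sum_{f,\varepsilon}\Lambda(\alpha(f,\varepsilon))+4\Lambda(\pi/4)=\vol P+\frac{\voct}2.
\end{equation}

Let $Z_i$ be the number of perfect matchings of $B$ that join $o$ to $v_i$. Regard the graph of $P$ as a link projection with Tait graph $G$, and star the regions $F_3$ and $F_4$. Take a matching counted by $Z_1$ or $Z_2$. Both $v_1$ and $v_2$ lie on $F_2$, so we may replace $o$ by $F_2$ and then match $v_0$ with $F_1$. This gives a perfect matching of the state graph, and distinct matchings give distinct results. Since $F_1$ is shaded, the corresponding spanning tree contains $e$. By Proposition \ref{states}, $Z_1+Z_2\le\tau^+(G,e)$.

Rotating the indices gives, in the same way,
\[
Z_3+Z_4\le\tau^+(G,e),\qquad Z_2+Z_3\le\tau^-(G,e),\qquad Z_4+Z_1\le\tau^-(G,e).
\]
Apply Lemma \ref{cover} at $o$, once for each of the two ways of dividing its edges into consecutive pairs. We get $h(p)\le\log\mu(G,e)$. Together with (\ref{concave}), this proves the lemma.
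\end{proof}

The \emph{$2$-sum} of two graphs along an edge $f$ is obtained by gluing them along $f$ and then deleting $f$. By Tutte's theorem \cite{Tu}, a $2$-connected graph is built by $2$-sums, in the pattern of a tree, from cycles, bonds and simple $3$-connected graphs. Here a bond is a graph with two vertices and at least two parallel edges. The $3$-connected pieces are uniquely determined, and we call them the \emph{$3$-connected components}. They are planar if the graph is planar.

\begin{theorem}\label{polyhedra}
Let $G$ be a $2$-connected planar graph with $3$-connected components $G_1,\dots,G_s$. Then
\[
\sum_{i=1}^s\Big(\vol P(G_i)+\frac{\voct}{2}\Big)\le\pi\log\frac{\tau(G)}{2},
\]
and $\pi$ cannot be replaced by a smaller constant.
\end{theorem}
\begin{proof}
We show, by induction on the number of pieces, that the left-hand side is at most $\pi\log\mu(G,e)$ for every edge $e$. For a single piece this is Lemma \ref{onepiece}, or the fact that $\mu=1$ for cycles and bonds.

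Otherwise write $G$ as the $2$-sum of $H$ and $H'$ along $f$, with $e$ in $H$. A spanning tree of $G$ is the same as a pair of spanning trees of $H$ and $H'$, exactly one of which contains $f$. So every spanning tree of $H$ gives at least $\mu(H',f)$ spanning trees of $G$. Hence $\mu(G,e)\ge\mu(H,e)\,\mu(H',f)$, and the induction is complete.

To see that $\pi$ is optimal, take the unit hemispheres centered at the points $(2i,2j)$ and $(2i+1,2j+1)$, for $i,j\in\mathbb Z$. Let $P_m$ be the region above all of them that lies over the rectangle $[0,2m]\times[1,2m+1]$. This is a right-angled ideal polyhedron; compare \cite{At}. By Lemma \ref{milnor}, the part over each unit square has volume $2\Lambda(\pi/4)$. So $\vol P_m=m^2\voct$.

We have $P_m=P(H_m)$, where $H_m$ is an $(m+1)\times m$ square grid with two more vertices, joined to each other and to two opposite sides of the grid. These graphs converge locally to the square lattice, whose tree entropy is $\voct/\pi$ per vertex. By \cite{Ly}, $\log\tau(H_m)/m^2$ tends to $\voct/\pi$. Thus $\vol P(H_m)/\log\tau(H_m)$ tends to $\pi$.
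\end{proof}

Belletti proved that a convex hyperbolic polyhedron with graph $G$ has volume at most $\vol P(G)$ \cite{Be}. His theorem allows finite, ideal and truncated hyperideal vertices. We obtain the following.

\begin{corollary}\label{convex}
Let $Q$ be a convex polyhedron of finite volume in $\mathbb H^3$, with graph $G$. Then
\[
\vol Q\le\pi\log\frac{\tau(G)}2-\frac{\voct}{2}.
\]
\end{corollary}

\section{Connection with the Vol-Det Conjecture and Twist Regions}\label{connection}
Theorem \ref{kashaev} shows that the Vol-Det conjecture follows from one half of the volume conjecture, and that this half is needed only along a subsequence.

\begin{corollary}\label{implies}
Let $L$ be a hyperbolic alternating link. If
\[
\limsup_{N\to\infty}\frac{2\pi}N\log|K_N(L)|\ge\vol(S^3\setminus L),
\]
then $\vol(S^3\setminus L)\le2\pi\log(\det(L)-1)$. In particular $L$ satisfies (\ref{voldet}).
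\end{corollary}
\begin{proof}
A reduced alternating diagram of $L$ is connected and has $\tau=\det(L)\ge2$. Apply (\ref{growth}).
\end{proof}

A reduced prime alternating diagram of a nontrivial link $L$ has a $2$-connected Tait graph $G$. Let $G_1,\dots,G_s$ be its $3$-connected components, and put
\[
\vol^\perp(L)=2\sum_{i=1}^s\vol P(G_i).
\]
This is the right-angled volume of Champanerkar, Kofman and Purcell \cite{CKP2}, written in terms of the Tait graph. They showed that it is a link invariant and a lower bound for the hyperbolic volume. Since $\det(L)=\tau(G)$, Theorem \ref{polyhedra} gives:

\begin{corollary}\label{rightangled}
Every nontrivial prime alternating link satisfies
\[
\vol^\perp(L)+s\,\voct\le2\pi\log\frac{\det(L)}2.
\]
In particular $\vol^\perp(L)<2\pi\log\det(L)$, and the constant $2\pi$ is optimal.
\end{corollary}

We end with the families studied in \cite{EHS}. Let $D$ be a prime, twist-reduced diagram with $r\ge2$ twist regions. It need not be alternating. Let $\Gamma$ be the trivalent planar graph obtained by replacing each twist region with an edge along its axis. This is the graph produced by the fusion formula. Write $L(k_1,\dots,k_r)$ for the link with $k_i\in\mathbb Z$ half twists in the $i$-th region.

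\begin{corollary}\label{twist}
Whenever $L(k_1,\dots,k_r)$ is hyperbolic,
\[
\vol\big(S^3\setminus L(k_1,\dots,k_r)\big)<2\pi\log\frac{\tau(\Gamma)}2-\voct.
\]
\end{corollary}
\begin{proof}
Encircle each twist region by an unknotted circle. By the work of Agol and D.~Thurston \cite[Appendix]{La}, see also \cite{Pu}, the graph $\Gamma$ is simple and $3$-connected, and the complement of the augmented link is hyperbolic and consists of two copies of $P(\Gamma)$. The complement of $L(k_1,\dots,k_r)$ is a Dehn filling of it. By Thurston's theorem, its volume is less than $2\vol P(\Gamma)$. Now apply Theorem \ref{polyhedra} to $\Gamma$.
\end{proof}

\section{Open Questions}\label{open}
By (\ref{growth}), the Vol-Det conjecture would follow from the inequality
\[
\vol(S^3\setminus L)\le2\pi\max_ph(p),
\]
where $p$ runs over the fractional matchings of the state graph. The volume conjecture implies this inequality. However, its statement involves no quantum invariants, and it may have a direct geometric proof. We have not found one.

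Our method gives only lower bounds for the number of spanning trees. The companion upper bound $2\pi\log\tau(G)\le\voct|E(G)|$ for planar graphs, conjectured by Kenyon and discussed in \cite{CKP1}, seems to need a different idea. Finally, it would be interesting to know whether webs for other Lie algebras give analogues of Theorem \ref{entropy} for the Ising model, or for planar graphs that are not bipartite.

\end{document}
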